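# The Ceresa cycle of every Fermat curve of degree at least four has infinite order modulo algebraic equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the statement in the title, which Bloch proved for the quartic in 1984. We also determine which cyclic Fermat quotients of odd prime-power degree have torsion Ceresa class, and show that the Griffiths group of the Fermat Jacobian of prime degree $p$ has rank at least $p^4/6-O(p^3)$. The proofs expand the Galois action on the fundamental group in powers of $\zeta-1$.

## 1. Introduction

Let $C$ be a smooth projective complex curve of genus $g$, embedded in its Jacobian $J$ by a base point. Let $W_d\subset J$ be the image of $C^d$, and put $W_d^-=(-1)_*W_d$. The *Ceresa cycle* $\mathrm{Cer}(C)=W_1-W_1^-$ defines a class in the Griffiths group $\mathrm{Gr}_1(J)$ of homologically trivial 1-cycles modulo algebraic equivalence. This class is independent of the base point and vanishes for hyperelliptic curves. If it has infinite order for $C$, then by push-forward it has infinite order for every cover of $C$.

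Ceresa [Ce] proved that it has infinite order for the very general curve of genus at least 3. The classical explicit test cases are the Fermat curves $F_N:u^N+v^N=1$ and their quotients. The best previous results are the following.

* Harris [Ha] showed that $\mathrm{Cer}(F_4)$ is not algebraically trivial, and Bloch [Bl] showed that it has infinite order. Further curves of small degree were studied by Kimura [Ki] and Tadokoro [Ta].
* Otsubo [Ot] showed numerically that the class of $\mathrm{Cer}(F_N)$ is *nonzero* for $4\le N\le1000$. He obtained infinite order conditionally on a hypergeometric value lying outside $\mathbb Q(\mu_N)$.
* Eskandari and Murty [EM] proved infinite order modulo *rational* equivalence when $N$ has a prime factor greater than 7, and raised the problem of the cyclic quotients of prime degree. Nemoto [Ne] treated some quotients, again modulo rational equivalence.
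* Some non-hyperelliptic Fermat quotients have torsion class, by Beauville–Schoen [BS] and Lilienfeldt–Shnidman [LS].
* Shnidman and Sweeting [SS] recently proved infinite order in the Griffiths group for large families of curves, using dual graphs at primes of bad reduction. Fermat Jacobians have complex multiplication, so these graphs are trees and that criterion gives nothing.

**Theorem A.** *For every $N\ge4$, the cycle $\mathrm{Cer}(F_N)$ has infinite order modulo algebraic equivalence. So does $W_d-W_d^-$ for $1\le d\le g-2$.*

**Theorem B.** *Let $N$ be a power of an odd prime $p$. Let $a,b,c\in\mathbb Z/N$ be nonzero, with sum zero, and not all divisible by $p$. Let $C$ be the smooth projective model of $v^N=u^a(1-u)^b$. Then $\mathrm{Cer}(C)$ has infinite order modulo algebraic equivalence if and only if $a,b,c$ are distinct and $N\neq9$. In that case the same holds for $W_d-W_d^-$, $1\le d\le g-2$.*

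So, in genus at least 2, the only torsion cases in Theorem B are the hyperelliptic curves and the Beauville–Schoen curve.

**Theorem C.** *For $p$ prime, the cycles defined over $\mathbb Q(\mu_p)$ generate a subgroup of $\mathrm{Gr}_1(\operatorname{Jac}F_p)$ of rank at least $p^4/6-O(p^3)$.*

We use Bloch's theorem when $4\mid N$, and the "only if" part of Theorem B is known.

**Method.** Rasmussen and Tamagawa [RT] filter the $p$-torsion of the Jacobian of a cyclic $p$-power cover of $\mathbb P^1$ by powers of $\zeta-1$. The graded pieces are Tate twists of modules built from the branch points, so the arithmetic of the cover is read off from the punctured line. We apply this idea one step further down the lower central series, where the Ceresa class lives. The leading term in $\zeta-1$ is then a single polynomial in the branching exponents, the same for all $p$. The analogous expansion for $H_1$ goes back to Ihara [I1], Anderson and Coleman.

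To know that the leading term survives modulo every $p$, we use the computer-assisted theorem $K_8(\mathbb Z)=0$ of [DEKM]. It is not needed for primes satisfying Vandiver's conjecture.

## 2. Preliminaries

Fix an odd prime $p$ and put $G=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q(\mu_{p^\infty}))$. Tate twists are trivial on $G$, and we omit them. Let $N\ge5$ be a power of $p$, or let $(p,N)=(3,6)$. Fix a primitive $N$-th root of unity $\zeta\in\overline{\mathbb Q}_p$.

### 2.1 Fermat curves

Let $\mathfrak F$ be the geometric fundamental group of $\mathbb P^1-\{0,1,\infty\}$ at the tangential base point $\overrightarrow{01}$. It is free profinite on the standard loops $x,y$, and we put $z=(xy)^{-1}$. Galois acts by

$$\sigma(x)=x^{\mathrm{cyc}(\sigma)},\qquad \sigma(y)=f_\sigma^{-1}y^{\mathrm{cyc}(\sigma)}f_\sigma ,$$

where $f_\sigma\in[\mathfrak F,\mathfrak F]$ records the action on the path from 0 to 1 [I2].

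Let $\Gamma$ be the quotient of $\mathfrak F$ by the relations $x^N=y^N=z^N=1$. The kernel $\Pi$ of $\Gamma\to(\mathbb Z/N)^2$ is, Galois-equivariantly, the geometric fundamental group of $F_N$ at $o=(0,1)$. We use $o$ and its images as base points.

Put $H=H_1(F_N,\mathbb Q_p(\zeta))$. Write $\chi=(a,b,c)$ for the character of $\Gamma$ sending $x,y,z$ to $\zeta^a,\zeta^b,\zeta^c$, so that $a+b+c=0$. The following is classical (see [Ot, §4]).

The dual of $H$ has a basis of eigenvectors $\eta_\chi$, defined over $\mathbb Q(\zeta)$, one for each $\chi$ with $a,b,c\ne0$. They satisfy $\eta_\chi(g\gamma g^{-1})=\chi(g)\eta_\chi(\gamma)$. Under a suitable embedding $\mathbb Q(\zeta)\subset\mathbb C$, the class $\eta_\chi$ is holomorphic exactly when
$$\langle a\rangle+\langle b\rangle+\langle c\rangle=N,$$
where $\langle\cdot\rangle$ is the representative in $\{1,\dots,N-1\}$. We then call $\chi$ *holomorphic*. Exactly one of $\chi^{\pm1}$ is holomorphic.

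The group $G$ preserves each eigenline. Hence **commutators in $G$ act trivially on $H$**.

A *triple* $T=(\chi_1,\chi_2,\chi_3)$ consists of characters $\chi_i=(a_i,b_i,c_i)$ with all entries nonzero and $\chi_1\chi_2\chi_3=1$. We view it as a $3\times3$ matrix with rows $\chi_i$, and put $\eta_T=\eta_{\chi_1}\wedge\eta_{\chi_2}\wedge\eta_{\chi_3}$. We call $T$ *transcendental* if $\chi_1^h,\chi_2^h,\chi_3^h$ are all holomorphic for some $h\in(\mathbb Z/N)^\times$.

### 2.2 Abel–Jacobi classes

Let $C$ be the quotient of $F_N$ by a subgroup of $(\mathbb Z/N)^2$. Let $Z$ be a homologically trivial 1-cycle on $\operatorname{Jac}C$ defined over $\mathbb Q(\mu_N)$. Its $p$-adic Abel–Jacobi class is represented by a Galois cocycle with values in $\bigwedge^3H_1(C,\mathbb Q_p)$.

If $\tau\in G$ is a commutator, the value $Z(\tau)$ of this cocycle is independent of the representative, and $Z(\tau^n)=nZ(\tau)$. Write $\mu(\tau)=\mathrm{Cer}(F_N)(\tau)$.

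We use the $p$-adic Harris–Pulte theorem of Hain and Matsumoto [HM, Theorem 3 and §5], in the following form.

> **(HM)** Let $\tau\in G$ act trivially on $H$. Consider its Johnson homomorphism $\gamma\mapsto\tau(\gamma)\gamma^{-1}$, from $H$ to the second lower central quotient $\bigwedge^2H/(\text{polarization})$. Up to a nonzero constant, it sends $\gamma$ to the contraction of $\mu(\tau)$ with the intersection functional $(\gamma\cdot-)$.

The next lemma is the standard coniveau argument, as in [Bl].

**Lemma 1.** *Let $T$ be a transcendental triple whose classes $\eta_{\chi_i}$ come from $C$. If a nonzero multiple of $Z$ is algebraically trivial, then $\eta_T(Z(\tau))=0$ for every commutator $\tau\in G$.*

*Proof.* By specialization, the algebraic equivalence holds over $\overline{\mathbb Q}$. So over some number field, $mZ=\Xi_*\delta$ for an integer $m>0$, a curve $D$, a degree-zero divisor $\delta$ on $D$, and a correspondence $\Xi$. Some power $\tau^n$ fixes that field, so $mnZ(\tau)\in\Xi_*H_1(D,\mathbb Q_p)$.

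The map $\Xi^*:H^3(\operatorname{Jac}C)\to H^1(D)$ has Hodge bidegree $(-1,-1)$. The class $\eta_T$ has type $(3,0)$ under some embedding of $\mathbb Q(\zeta)$. Hence $\Xi^*\eta_T=0$ over $\mathbb Q(\zeta)$, and therefore over $\mathbb Q_p(\zeta)$. ∎

### 2.3 Two Galois elements

Let $\pi$ be the maximal pro-$p$ quotient of $\mathfrak F$, with lower central series $\pi(m)$. Its graded Lie algebra is free over $\mathbb Z_p$ on $x,y$. In it put $z=-x-y$ and $w=[x,y]$.

Let $G(m)=\{\sigma\in G:f_\sigma\in\pi(m)\}$. For $\sigma\in G(m)$, the degree $m$ class $\varphi$ of $f_\sigma$ satisfies

$$\varphi(x,y)+\varphi(y,x)=0,\qquad \varphi(x,y)+\varphi(y,z)+\varphi(z,x)=0,$$
$$[y,\varphi(x,y)]+[z,\varphi(x,z)]=0 .$$

In degrees 2 to 5 the only solutions are the multiples of

$$\varphi_3=[x+y,w],\qquad \varphi_5=\Omega\varphi_3+2[w,[y-x,w]],$$

where $\Omega=(\operatorname{ad}x)^2+(\operatorname{ad}y)^2+(\operatorname{ad}z)^2$. See [I2, I3] for these facts. In degree 5, the first two equations leave the span of the two summands of $\varphi_5$, and the third fixes their ratio.

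Thus $G=G(3)$, and for $m=3,5$ the class of $f_\sigma$ is $\nu_m(\sigma)\varphi_m$ for a homomorphism $\nu_m$ on $G(m)$.

Let $\kappa_m:G\to\mathbb Z_p$ be the Soulé character. Modulo $p$ it is the Kummer character of
$$\epsilon_m=\prod_{j=1}^{p-1}(1-\zeta_p^j)^{j^{m-1}}.$$
We use two further results.

* (Ihara; see [Sh, §2].) On $G(m)$, the character $\kappa_m$ is $\pm(p^{m-1}-1)(m-1)!$ times the coefficient of $(\operatorname{ad}x)^{m-1}y$ in $\varphi$. So $\kappa_3=\pm2(p^2-1)\nu_3$ and $\kappa_5=\pm48(p^4-1)\nu_5$.
* (Sharifi [Sh, Proposition 6].) For odd $m$ with $3\le m\le p$, we have $\kappa_m(G(m))=\kappa_m(G)$. For $p=3$, surjectivity of $\kappa_3$ gives $\kappa_5(G(5))=3\mathbb Z_3$.

**Lemma 2.** *For $m=3,5$ there is $\sigma_m\in G(m)$ with $\nu_m(\sigma_m)\in\mathbb Z_p^\times$.*

*Proof.* By these two results, it suffices to show that $\kappa_m$ is surjective when $m\in\{3,5\}$ and $m\le p$. If $m=p$, then $\epsilon_m$ equals $p$ up to $p$-th powers, and surjectivity follows.

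Suppose $m<p$. We have $K_4(\mathbb Z)=0$ [Ro] and $K_8(\mathbb Z)=0$ [DEKM]. By [Ku], the vanishing of $K_{2m-2}(\mathbb Z)$ implies that the eigenspace of index $p-m$ of the $p$-class group of $\mathbb Q(\mu_p)$ vanishes. By [Wa, Theorem 15.7], $\epsilon_m$ is then not a $p$-th power in $\mathbb Q(\mu_p)$. It lies in an even eigenspace, so it is not a $p$-th power in $\mathbb Q(\mu_{p^\infty})$ either. ∎

## 3. An affine action that detects the Ceresa cycle

Let $(R,\mathfrak m)$ be a complete Noetherian local domain with residue field $\mathbb F_p$. Take $\alpha_1,\alpha_2\in\pm1+\mathfrak m$ and $\beta_1,\beta_2\in1+\mathfrak m$. For $r_1,r_2,t\in R$, define a continuous representation $\rho=\rho_{r_1,r_2,t}$ of $\mathfrak F$ by

$$\rho(x)=\begin{pmatrix}\alpha_1\alpha_2&0&0\\0&\alpha_2&0\\0&0&1\end{pmatrix},\qquad \rho(y)=\begin{pmatrix}\beta_1\beta_2&r_1&t\\0&\beta_2&r_2\\0&0&1\end{pmatrix}.$$

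For any $g\in\mathfrak F$, the entries $(1,2)$ and $(2,3)$ of $\rho(g)$ are multiples of $r_1$ and $r_2$, and the entry $(1,3)$ is a linear combination of $t$ and $r_1r_2$. The coefficients do not depend on $(r_1,r_2,t)$. This is clear for words in $x,y$, and follows in general by continuity.

For $\sigma\in G$ we have $\rho(\sigma x)=\rho(x)$ and $\rho(\sigma y)=\rho(f_\sigma^{-1}yf_\sigma)$. So $\rho\circ\sigma$ belongs to the same family, with parameters

$$\big(\psi_1(\sigma)r_1,\ \ \psi_2(\sigma)r_2,\ \ \psi_3(\sigma)t+\psi_0(\sigma)r_1r_2\big).$$

Here $\psi_1,\psi_2,\psi_3$ are characters $G\to R^\times$. The ratio $t/(r_1r_2)$ therefore transforms by an affine map, which we write as

$$A_\sigma(t)=t+P_\sigma t+Q_\sigma .$$

This is a right action of $G$, compatible with change of $R$. The maps $A_\sigma$ and $A_{\sigma'}$ commute exactly when
$$K(\sigma,\sigma')=P_\sigma Q_{\sigma'}-P_{\sigma'}Q_\sigma$$
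vanishes. For a triple $T$, write $K_T$ for this quantity when $R=\mathbb Z_p[\zeta]$, $\alpha_i=\chi_i(x)$ and $\beta_i=\chi_i(y)$.

**Proposition 3.** *Suppose $K_T(\sigma,\sigma')\ne0$, and let $\tau$ be the commutator of $\sigma$ and $\sigma'$. Then $\eta_T(\mu(\tau))\neq0$.*

*If moreover $T$ is transcendental and the $\eta_{\chi_i}$ come from the quotient $C$, then $\mathrm{Cer}(C)$ has infinite order modulo algebraic equivalence.*

*Proof.* Put $\rho=\rho_{1,1,0}$. Each of $\rho(x),\rho(y),\rho(z)$ has three distinct eigenvalues in $\mu_N$. So $\rho$ factors through $\Gamma$, and $\rho(\Pi)$ is unipotent.

On $\Pi$, the entries $(1,2)$ and $(2,3)$ are homomorphisms with eigencharacters $\chi_1$ and $\chi_2$. They are nonzero, because the corresponding $2\times2$ blocks of $\rho(x)$ and $\rho(y)$ do not commute. After scaling, they are $\eta_{\chi_1}$ and $\eta_{\chi_2}$. The entry $(1,3)$ then induces $\eta_{\chi_1}\wedge\eta_{\chi_2}$ on the second lower central quotient of $\Pi$.

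Since $\tau$ is a commutator, $\rho\circ\tau=\rho_{1,1,t_0}$ for some $t_0$, and $t_0\ne0$ by hypothesis. The two representations differ only in the entry $(1,3)$. So, writing $E_{ij}$ for the matrix units,
$$\rho(\tau g)=(1+e(g)E_{13})\rho(g),$$
where $e(gg')=e(g)+\chi_1\chi_2(g)\,e(g')$, $e(x)=0$ and $e(y)=t_0$.

The restriction of $e$ to $\Pi$ is a homomorphism with eigencharacter $\chi_1\chi_2$. It is nonzero, because
$$e(xyx^{-1}y^{-1})=(\alpha_1\alpha_2-1)t_0\neq0 .$$

Let $\gamma$ span the $\chi_1\chi_2$-eigenline of $H$. Then $e(\gamma)\ne0$, and $(\gamma\cdot-)$ is a multiple of $\eta_{\chi_3}$. On $\Pi$, the value $e(g)$ is the entry $(1,3)$ of $\rho(\tau(g)g^{-1})$. So by (HM), $e(\gamma)$ is a multiple of $\eta_T(\mu(\tau))$. This proves the first claim.

The second follows from Lemma 1, since $\mathrm{Cer}(F_N)$ pushes forward to a positive multiple of $\mathrm{Cer}(C)$. ∎

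## 4. The leading term

Take the universal ring
$$\Lambda=\mathbb Z_p[[\alpha_1-1,\ \beta_1-1,\ \alpha_2-1,\ \beta_2-1]],$$
and put $K=K(\sigma_3,\sigma_5)\in\Lambda$. The *leading form* of a power series is its nonzero homogeneous part of lowest degree. We write it in variables $a_i,b_i$ standing for $\alpha_i-1,\beta_i-1$.

This notation is compatible with specialization. Let $N$ be a power of $p$, and let a series have leading form $\Phi$ of degree $d$. Its value at $\alpha_i=\zeta^{a_i}$, $\beta_i=\zeta^{b_i}$ is congruent to

$$\Phi(a_1,b_1,a_2,b_2)\,(\zeta-1)^d \pmod{(\zeta-1)^{d+1}}.\tag{1}$$

Put $s_i=a_i+b_i$, and
$$A=a_1+a_2,\qquad B=b_1+b_2,\qquad S=A+B.$$
Put $c_i=-s_i$ for $i=1,2$, and $(a_3,b_3,c_3)=(-A,-B,S)$. Finally, define

$$V(a,b)=(b-a)(2a+b)(a+2b),$$
$$\Delta=3V(a_2,b_2)-3V(a_1,b_1)-V(a_2-a_1,\,b_2-b_1).$$

If $a+b+c=0$, then $V(a,b)=(a-b)(b-c)(c-a)$. Since $V$ is homogeneous of degree 3,

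$$\Delta=V(h_1,h_2)\,V(a,b)\qquad\text{when }(a_i,b_i)=h_i(a,b).\tag{2}$$

**Proposition 4.** *The leading form of $K$ is a $p$-adic unit times $a_1a_2BS\Delta$.*

*Proof.* Regard $r_1,r_2,t$ as further variables of degree 1. Let $X,Y$ be the linear parts of $\rho(x)-1$ and $\rho(y)-1$. If $f_\sigma\in\pi(m)$ has class $\varphi$, then up to terms of higher degree

$$\rho(f_\sigma)=1+\varphi(X,Y),\qquad \rho(\sigma y)-\rho(y)=[Y,\varphi(X,Y)].$$

So $P_\sigma$ has no terms of degree below $m$, and $Q_\sigma$ has none of degree below $m-1$. To read off the terms of these degrees, we may set $r_1=r_2=1$ in the polynomial matrix $[Y,\varphi(X,Y)]$. Thus
$$X=\mathrm{diag}(A,a_2,0),\qquad Y=\mathrm{diag}(B,b_2,0)+E_{12}+E_{23}+tE_{13}.$$

Write $(u_1,u_2;v)=u_1E_{12}+u_2E_{23}+vE_{13}$. Then

$$[X,(u_1,u_2;v)]=(a_1u_1,\,a_2u_2;\,Av),$$
$$[Y,(u_1,u_2;v)]=(b_1u_1,\,b_2u_2;\,Bv+u_2-u_1).$$

If $\varphi(X,Y)=(u_1,u_2;v)$, the required terms of $P_\sigma t+Q_\sigma$ are therefore

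$$Bv+u_2-u_1-t(b_1u_1+b_2u_2).\tag{3}$$

Put $q_i=a_i^2+b_i^2+c_i^2$ and $e_i=a_i+2b_i$. The two bracket formulas give

$$w=(a_1,a_2;At),\qquad \varphi_3=(a_1s_1,\ a_2s_2;\ SAt+a_2-a_1),$$
$$\Omega(u_1,u_2;v)=\big(q_1u_1,\ q_2u_2;\ q_3v+(e_1+2e_2)u_2-(2e_1+e_2)u_1\big),$$
$$[w,[Y-X,w]]=\big(0,0;\ a_1a_2(b_2-a_2-b_1+a_1)\big).$$

So for $\varphi=\varphi_m$, expression (3) is $P_mt+Q_m$, where

$$P_3=\sum_{i=1}^3a_ib_ic_i,\qquad Q_3=S(a_2-a_1)+a_2b_2-a_1b_1,\qquad P_5=\sum_{i=1}^3q_ia_ib_ic_i,$$

$$\begin{aligned}Q_5={}&B\big[q_3(a_2-a_1)+(e_1+2e_2)a_2s_2-(2e_1+e_2)a_1s_1\\&\quad+2a_1a_2(b_2-a_2-b_1+a_1)\big]+q_2a_2s_2-q_1a_1s_1 .\end{aligned}$$

Multiplying out gives the identity

$$P_3Q_5-P_5Q_3=a_1a_2BS\Delta\qquad\text{in }\mathbb Z[a_1,b_1,a_2,b_2].$$

The leading form of $K$ is this polynomial times the unit $\nu_3(\sigma_3)\nu_5(\sigma_5)$. ∎

## 5. Proof of Theorem A for $d=1$

The curve $F_N$ covers $F_M$ when $M\mid N$. Every $N\ge4$ is divisible by 4, 6, 9 or a prime $p\ge5$, and $N=4$ is Bloch's theorem. In the remaining cases we exhibit a triple $T$ of holomorphic characters with $K_T\ne0$, and apply Proposition 3.

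### 5.1 Degree $p\ge5$

Take the rows $(1,1,p-2)$, $(1,p-2,1)$, $(p-2,1,1)$. Then $a_1a_2BS\Delta\equiv-54\not\equiv0\pmod p$. So $K_T(\sigma_3,\sigma_5)\neq0$ by Proposition 4 and (1).

### 5.2 Degree 9

Take the rows $(4,2,3)$, $(4,3,2)$, $(1,4,4)$. Then $3\nmid a_1a_2BS$ and $\Delta\equiv-V(0,1)=-2\pmod3$. Again $K_T(\sigma_3,\sigma_5)\ne0$.

### 5.3 Degree 6

Let $p=3$, and take the rows $(1,2,3)$, $(3,2,1)$, $(2,2,2)$. These characters have order 3 on the double cover
$$U=\mathbb P^1-\{0,\pm1,\infty\}\longrightarrow\mathbb P^1-\{0,1,\infty\},\qquad u\mapsto u^2,$$
so we run the same argument on $U$.

The pro-3 fundamental group $\pi'$ of $U$ is free on $x^2$, $y$, $xyx^{-1}$. Let $e_0,e_+,e_-$ be their classes in the graded Lie algebra $L$ of $\pi'$. Conjugation by $x$ induces the involution $*$ of $L$ that fixes $e_0$ and swaps $e_\pm$. We view $f_\sigma$ in $\pi'$.

**Degree one.** Since $f_\sigma\in[\mathfrak F,\mathfrak F]$, its class in $L_1$ has the form $k(\sigma)(e_--e_+)$. The function $1+u$ runs from 1 to 2 along the path from 0 to 1. Hence $k$ is, up to sign, the Kummer character of 2.

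Modulo 3, $\nu_3$ is up to sign the Kummer character of 3. So $(k,\nu_3):G\to\mathbb Z_3^2$ is surjective. Choose $\sigma,\sigma'\in G$ with
$$k(\sigma)=1,\qquad k(\sigma')=0,\qquad \nu_3(\sigma')=-1 .$$

**The leading term of $f_{\sigma'}$.** Suppose $f_{\sigma'}\in\pi'(m)$ with $m\ge2$, and let $\varphi\in L_m$ be its class. Then $\sigma'$ induces the derivation
$$e_0\mapsto0,\qquad e_+\mapsto[e_+,\varphi],\qquad e_-\mapsto[e_-,\varphi^*].$$

Since $\sigma'$ preserves the conjugacy class of a loop around $\infty$, this derivation sends $e_0+e_++e_-$ to $-[e_0+e_++e_-,\theta_0]$ for some $\theta_0\in L_m$. The element $\theta_0$ is unique, so $\theta_0^*=\theta_0$. Put $\theta_+=\varphi+\theta_0$ and $\theta_-=\theta_+^*$. Then

$$[e_0,\theta_0]+[e_+,\theta_+]+[e_-,\theta_-]=0.\tag{4}$$

Over $\mathbb Q_3$, the solutions of (4) form a space of dimension $3\operatorname{rk}L_m-\operatorname{rk}L_{m+1}$.

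For $m=2$ this dimension is $9-8=1$, and the solution is the Jacobi identity. There $\theta_0$ is a multiple of $[e_+,e_-]$, which is anti-invariant under $*$. So the solution is zero and $f_{\sigma'}\in\pi'(3)$.

For $m=3$ the dimension is $24-18=6$. Put $w_\pm=[e_0,e_\pm]$ and $w_0=[e_+,e_-]$. For a symmetric $3\times3$ matrix $(m_{ij})$ put $D_i=\sum_jm_{ij}w_j$, and set

$$\theta_0=[e_+,D_+]+[e_-,D_-],\quad \theta_+=[e_-,D_0]-[e_0,D_+],\quad \theta_-=-[e_+,D_0]-[e_0,D_-].$$

The left side of (4) becomes $\sum_i[w_i,D_i]=0$. The kernel of $L_1\otimes L_2\to L_3$ is spanned by the Jacobi relation, which involves all three generators. So different matrices give different solutions, and we have found them all.

Symmetry under $*$ forces
$$D_\pm=m_1w_\pm+m_2w_\mp\pm m_3w_0,\qquad D_0=m_3(w_+-w_-)+m_4w_0,$$
and we have

$$\varphi=\theta_+-\theta_0=-[e_0+e_+,D_+]+[e_-,D_0-D_-].\tag{5}$$

To find the $m_i$, we use four maps over $\mathbb Q$ from $U$ to a line with three rational punctures. On each target, $\sigma'$ induces the derivation $x\mapsto0$, $y\mapsto-[y,\varphi_3]$ modulo inner derivations, where $x,y$ are the classes of any two punctures.

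A degree 3 derivation $x\mapsto[x,\theta']$, $y\mapsto[y,\theta'']$ is of this form exactly when $\theta''-\theta'=-\varphi_3$. Substituting in the formulas for the $\theta_i$ gives:

| Map | Effect on $L$ | Equation |
|---|---|---|
| fill in $-1$ | $e_-=0$ | $m_1=1$ |
| fill in $0$ | $e_0=0$ | $m_4=1$ |
| fill in $\infty$ | $e_0=-e_+-e_-$ | $2m_1-2m_2+4m_3+m_4=1$ |
| $u\mapsto u^2$ | $e_0\mapsto2x,\ e_\pm\mapsto y$ | $4(m_1+m_2)=1$ |

Hence $(m_1,m_2,m_3,m_4)=(1,-\tfrac34,-\tfrac78,1)\equiv(1,0,1,1)\pmod 3$.

**The two affine maps.** Put $\lambda=\zeta^2-1$ and use the representations $\rho_{\lambda,\lambda,\lambda t}$, $t\in\mathbb Z_3[\zeta]$. This only rescales the affine coordinate. We have $\rho(x)=\mathrm{diag}(\zeta^4,-1,1)$. Modulo $\lambda^2$, the generators of $\pi'$ map to $1+\lambda X_0$ and $1+\lambda Y_\pm$, where

$$X_0=\mathrm{diag}(1,0,0),\qquad Y_\pm=\mathrm{diag}(2,1,0)\pm(E_{12}+E_{23})+tE_{13}.$$

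Suppose a Galois element has $f\in\pi'(m)$, with class evaluating to $(u_1,u_2;v)$ at $(X_0,Y_+,Y_-)$. Exactly as in (3), its affine map moves $t$ by
$$\lambda^m\big(2v+u_2-u_1-t(u_1+u_2)\big)\pmod{\lambda^{m+1}}.$$

For $\sigma$ we have $Y_--Y_+\equiv(1,1;0)$ modulo 3. So $P_\sigma\equiv\lambda$ and $Q_\sigma\equiv0\pmod{\lambda^2}$.

For $\sigma'$ we have $P_{\sigma'}\equiv0\pmod{\lambda^3}$. To find $Q_{\sigma'}$, put $t=0$ and compute modulo 3:
$$w_\pm=\pm(1,0;0),\quad w_0=(1,1;0),\quad D_\pm=\pm(2,1;0),\quad D_0=(0,1;0).$$
Then (5) gives $\varphi=-(1,1;-1)+(2,2;0)=(1,1;1)$. So $Q_{\sigma'}\equiv2\lambda^3\pmod{\lambda^4}$.

Therefore $P_\sigma Q_{\sigma'}-P_{\sigma'}Q_\sigma\equiv2\lambda^4\not\equiv0\pmod{\lambda^5}$. The two maps do not commute, as required. ∎

## 6. Proof of Theorem B for $d=1$

If two of $a,b,c$ coincide, then $C$ is isomorphic to $v^N=u(1-u)$, which is elliptic or hyperelliptic. If $N=9$ and they are distinct, then $(a,b,c)=(1,2,6)$ up to order and a unit factor. This is the curve $v^3=u^4+u$ [LS], whose class is torsion by [BS].

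For the converse we need some exact factors of $K$, because its leading form can vanish modulo $p$ at the relevant points.

### 6.1 Factoring $K$

**Lemma 5.** *We have $K=(\alpha_1-1)(\alpha_2-1)K'$, where $K'\in\Lambda$ has leading form a unit times $BS\Delta$. Moreover, $K'$ vanishes at every triple of $p$-power order that has two equal rows or two equal columns.*

*Proof.* Work over $\Lambda/(\alpha_1-1)$. The matrix $1+E_{12}$ commutes with $\rho(x)$, and it conjugates $\rho_{0,r,0}$ to $\rho_{\delta,r,r}$, where $\delta=\beta_2-\beta_1\beta_2\ne0$.

The action of $G$ commutes with conjugation and preserves the family $\rho_{0,r,0}$. So all the $A_\sigma$ fix $1/\delta$, and they commute. Thus $\alpha_1-1$ divides $K$. The same argument with $1+E_{23}$ and $\rho_{r,0,0}$ shows that $\alpha_2-1$ divides $K$. The leading form of $K'$ follows from Proposition 4.

At a triple we have $\alpha_i\ne1$. So by Proposition 3, it suffices for the last claim to show $\eta_T(\mu(\tau))=0$. If two rows are equal, then $\eta_T=0$.

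If two columns are equal, the $\eta_{\chi_i}$ come from a hyperelliptic cyclic quotient $C'$. Its three points over $0,1,\infty$ differ by $N$-torsion, and one of them is a Weierstrass point. Hence $[N]_*\mathrm{Cer}(C')=0$. Since $[N]_*$ acts on $\bigwedge^3H_1$ by $N^3$, we get $\mathrm{Cer}(C')(\tau)=0$. ∎

Now let $a,b,c$ be as in Theorem B, and distinct. Let $\mathcal H$ be the set of $h\in\mathbb Z/N$ such that $(ha,hb,hc)$ has nonzero entries and is holomorphic.

**Proposition 6.** *Let $h_1,h_2,h_3\in\mathcal H$ be distinct, with sum zero, and not all divisible by $p$. Suppose that either $h_1,h_2,h_3$ or $a,b,c$ are distinct modulo $p$. Then $\mathrm{Cer}(C)$ has infinite order modulo algebraic equivalence.*

*Proof.* Permuting $a,b,c$ changes neither $\mathcal H$ nor the isomorphism class of $C$. So we may order both sets so that $p\nmid h_3bc$. By Proposition 3 and Lemma 5, it suffices to show that $K'$ is nonzero at the triple with rows $h_i(a,b,c)$.

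Suppose first that the $h_i$ are distinct modulo $p$. Lift them to integers with sum zero, and put
$$\Psi(\alpha,\beta)=K'(\alpha^{h_1},\beta^{h_1},\alpha^{h_2},\beta^{h_2})\in\mathbb Z_p[[\alpha-1,\beta-1]],\qquad\gamma=(\alpha\beta)^{-1}.$$
By (2), its leading form, in variables $\mathsf a,\mathsf b$, is a unit times $\mathsf b(\mathsf a+\mathsf b)V(\mathsf a,\mathsf b)$.

By Lemma 5, $\Psi(\xi,\xi)=0$ for every root of unity $\xi$ of sufficiently large $p$-power order. A nonzero power series over $\mathbb Z_p$ has finitely many zeros in the open unit disc, so $\alpha-\beta$ divides $\Psi$. Likewise $\beta-\gamma$ and $\gamma-\alpha$ divide $\Psi$. These are non-associate primes, so
$$\Psi=(\alpha-\beta)(\beta-\gamma)(\gamma-\alpha)\Psi_1,$$
and $\Psi_1$ has leading form a unit times $\mathsf b(\mathsf a+\mathsf b)$. At $(\zeta^a,\zeta^b)$ the first three factors are nonzero, and $\Psi_1$ is nonzero by (1).

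Suppose instead that $a,b,c$ are distinct modulo $p$. Lift them to integers with sum zero, and consider $K'(\xi_1^a,\xi_1^b,\xi_2^a,\xi_2^b)$, with $\xi_3=(\xi_1\xi_2)^{-1}$. The same argument, using equal rows, factors this series as
$$(\xi_1-\xi_2)(\xi_2-\xi_3)(\xi_3-\xi_1)\Psi_1 .$$
Now the leading form of $\Psi_1$ is a unit times that of $(\xi_3-1)^2$. Every factor is nonzero at $\xi_i=\zeta^{h_i}$. ∎

### 6.2 Finding the $h_i$

Assume $N\ne9$. The following small cases are checked directly.

| $N$ | $(a,b,c)$ | $h_1,h_2,h_3$ |
|---|---|---|
| 7 | (1,2,4) | 1, 2, 4 |
| 11 | (1,2,8) | 1, 3, 7 |
| 13 | (1,2,10) | 1, 4, 8 |
| 13 | (1,3,9) | 1, 3, 9 |
| 17 | (1,2,14) | 1, 5, 11 |
| 17 | (1,3,13) | 1, 4, 12 |
| 27 | (3,1,23) | 1, 6, 20 |
| 27 | (3,2,22) or (3,7,17) | 1, 10, 16 |

Up to order and unit factors, the table lists all distinct $a,b,c$ with $N\le17$ prime, and all those with $N=27$ having an entry divisible by 3 but not by 9.

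**Case 1: $a,b,c$ are distinct and nonzero modulo $p$.** The curve $C$ covers the curve of degree $p$ with the same exponents, so we may take $N=p$. By the table we may assume $p\ge19$.

The theorem of Dias da Silva and Hamidoune [DH] says that sums of three distinct elements of a set $\mathcal A\subset\mathbb F_p$ take at least $\min(p,3|\mathcal A|-8)$ values. Here $|\mathcal H|=(p-1)/2$, so $3|\mathcal H|-8\ge p$ and zero is such a sum.

**Case 2: one entry, say $a$, has $p$-adic valuation $j\ge1$.** Then $a,b,c$ are distinct modulo $p$. If $p^j=3$, pass to the quotient of degree 27 and use the table.

Otherwise pass to the quotient of degree $N=p^{j+1}\neq9$. Scale so that $b=1$ and $a=eN/p$ with $p\nmid e$. If $0<h<N$ and $eh\equiv r\pmod p$ with $0<r<p$, then
$$h\in\mathcal H\iff h/N+r/p<1 .$$

Choose $h_2$ with
$$\frac{N-p}2<h_2<\frac{N+p}2,\qquad eh_2\equiv\frac{p-1}2\pmod p.$$
Put $h_3=h_2-p$ and $h_1=N-h_2-h_3$. Then $0<h_1<2p$ and $eh_1\equiv1\pmod p$. Since $N\ge p^2$, all three lie in $\mathcal H$.

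They are distinct. For $p\ge5$ we have $h_1\not\equiv h_2\equiv h_3\pmod p$. For $p=3$ we have $N\ge27$, so $h_1<6<h_3<h_2$.

**Case 3: two of $a,b,c$ are congruent modulo $p$.** Then all three are units and $N\ge p^2$. For every $h\ne0$, exactly one of $\pm h$ lies in $\mathcal H$. Put
$$\mathcal S_\pm=\{h\equiv1\bmod p:\ \pm h\in\mathcal H\}.$$

The function $(\langle ha\rangle+\langle hb\rangle+\langle hc\rangle)/N$ equals 1 on $\mathcal S_+$ and 2 on $\mathcal S_-$. As $h$ runs over the class of 1 modulo $p$, each of $ha,hb,hc$ runs over a nonzero class modulo $p$. So the average of this function differs from $3/2$ by at most $3(p-2)/(2N)<1/2$. Hence both sets are nonempty.

Put $n=N/p$. The difference set $\mathcal S_--\mathcal S_+$ consists of nonzero multiples of $p$, and it has at least $\max|\mathcal S_\pm|\ge(n+1)/2$ elements. Only $(n-1)/2$ nonzero multiples of $p$ lie outside $\mathcal H$.

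So $h'-h\in\mathcal H$ for some $h\in\mathcal S_+$ and $h'\in\mathcal S_-$. The elements $h,\,-h',\,h'-h$ of $\mathcal H$ have sum zero and are congruent to $1,-1,0$ modulo $p$.

In every case Proposition 6 applies. ∎

## 7. Higher cycles and ranks

### 7.1 The cycles $W_d-W_d^-$

Let $C$ be one of the curves for which we have shown infinite order. Work with $\mathbb Q$-cycles modulo algebraic equivalence. Beauville's decomposition [Be] is $[C]=\sum_{s=0}^{g-1}C_{(s)}$, with $[n]_*C_{(s)}=n^{2+s}C_{(s)}$.

We claim that $C_{(1)}\ne0$. The functional $Z\mapsto\eta_T(Z(\tau))$ of Lemma 1 is multiplied by $n^3$ under $[n]_*$, so it sees only the component $s=1$. This proves the claim wherever we applied Proposition 3. For $F_4$ it holds because $\mathrm{Cer}=2C_{(1)}$ in genus 3. It passes to covers by push-forward.

In terms of the Pontryagin product, $W_d=[C]^{*d}/d!$. So the component $s=1$ of $W_d-W_d^-$ is
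$$\frac2{(d-1)!}\,C_{(0)}^{*(d-1)}*C_{(1)}.$$
Its Fourier transform is a nonzero multiple of $\Theta^{d-1}\cdot\widehat{C_{(1)}}$. Here $\Theta$ is the theta class, and $\widehat{C_{(1)}}$ is a nonzero codimension 2 class belonging to the motive $h^3(J)$.

By Künnemann [Kü], multiplication by $\Theta^{g-3}$ is an isomorphism of Chow motives from $h^3(J)$ to a twist of $h^{2g-3}(J)$. So the class above is nonzero for $1\le d\le g-2$. This completes the proofs of Theorems A and B. ∎

### 7.2 Proof of Theorem C

Let $N=p$, and let $\tau$ be the commutator of $\sigma_3$ and $\sigma_5$. Let $\mathcal T$ be the set of transcendental triples with $\eta_T(\mu(\tau))\ne0$, taken up to the order of the rows.

For $\varepsilon\in\mathbb Z[(\mathbb Z/p)^2]$, acting as an endomorphism of the Jacobian, the cycle $Z_\varepsilon=\varepsilon_*\mathrm{Cer}(F_p)$ is defined over $\mathbb Q(\mu_p)$. It satisfies
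$$\eta_T(Z_\varepsilon(\tau))=\chi_1(\varepsilon)\chi_2(\varepsilon)\chi_3(\varepsilon)\,\eta_T(\mu(\tau)).$$

The $\chi(\varepsilon)$ are independent linear forms in $\varepsilon$, so distinct cubic monomials in them are linearly independent functions. The vectors $\big(\eta_T(Z_\varepsilon(\tau))\big)_{T\in\mathcal T}$ therefore span $\mathbb Q_p(\zeta)^{\mathcal T}$. By Lemma 1, the $Z_\varepsilon$ generate a subgroup of the Griffiths group of rank at least $|\mathcal T|$.

It remains to count $\mathcal T$. By Propositions 3 and 4, all but $O(p^3)$ vectors $\mathbf v=(a_1,b_1,a_2,b_2)\in\mathbb F_p^4$ define a triple with $\eta_T(\mu(\tau))\ne0$.

Fix a small neighbourhood $\mathcal O$ of $(\frac13,\frac13,\frac13,\frac13)$ in $(\mathbb R/\mathbb Z)^4$. The triple is transcendental if $h\mathbf v/p\in\mathcal O$ for some $h$. Fix a real trigonometric polynomial $\Phi$ that has positive mean and is negative outside $\mathcal O$.

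Only $O(p^3)$ vectors $\mathbf v$ are orthogonal modulo $p$ to a nonzero frequency of $\Phi$. For every other $\mathbf v$ we have $\sum_{h\bmod p}\Phi(h\mathbf v/p)>0$, so some $h\mathbf v/p$ lies in $\mathcal O$. Dividing by the six orderings of the rows gives $|\mathcal T|\ge p^4/6-O(p^3)$. ∎
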